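\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}\newcommand{\cT}{\mathcal T}\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\Pro}{\mathbb P}\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}\newcommand{\sub}{\subseteq}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1. #2.}}

\title{Optimal packings of bounded degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

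\begin{document}

\begin{abstract}
We characterise, for large $n$, the families of bounded degree graphs which decompose $K_n$: the degree sequences must pack without a collision between edges whose endvertices have rare degrees. In particular, this proves the conjecture of Glock, Joos, Kim, K\"uhn and Osthus on decompositions into regular graphs. We also show that every family of bounded degree graphs with at most $\binom n2-Cn$ edges packs into $K_n$, and that no spare edges are needed for trees of order at most $n-C$. These results follow from a theorem on quasi-random graphs, which also gives the optimal number of trees in the decomposition theorem of Joos, Kim, K\"uhn and Osthus. The proof combines random embeddings, a fractional correction argument and a new absorber.
\end{abstract}
\maketitle

\section{Introduction}

A family $\cH$ of graphs \emph{packs} into a graph $G$ if $G$ contains pairwise edge-disjoint copies of its members. If moreover $e(\cH):=\sum_{H\in\cH}e(H)$ equals $e(G)$, then $G$ \emph{decomposes} into $\cH$. Many classical objects, such as Steiner triple systems, resolvable designs and Hamilton decompositions, are decompositions of $K_n$ into graphs of bounded degree.

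For approximate decompositions the structure of these graphs is irrelevant. Kim, K\"uhn, Osthus and Tyomkyn~\cite{KKOT} showed that any bounded degree graphs on at most $n$ vertices with $(1-o(1))\binom n2$ edges in total pack into $K_n$, and Allen, B\"ottcher, Hladk\'y and Piguet~\cite{ABHP} extended this to degenerate graphs. Exact results have needed many of the graphs to contain leaves, long paths of degree two vertices, or small components. We show that no such structure is needed.

\subsection{Packing into complete graphs}

Gy\'arf\'as and Lehel~\cite{GL} conjectured that $K_n$ decomposes into any trees $T_1,\dots,T_n$ with $|T_i|=i$. Following an approximate result of B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT}, Joos, Kim, K\"uhn and Osthus~\cite{JKKO} proved this for bounded degree trees and large $n$. More generally, they showed that a family of bounded degree graphs with $\binom n2$ edges decomposes $K_n$ if it contains $(1/2+\delta)n$ trees of order between $\delta n$ and $(1-\delta)n$. Allen, B\"ottcher, Clemens and Taraz~\cite{ABCT} and Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz~\cite{ABCHPT} relaxed the degree bound for trees to $cn/\log n$. They also treated degenerate graphs, provided that linearly many of them are far from spanning and rich in leaves or bare paths. For trees of arbitrary degree, see~\cite{JM,KS2,MPS}.

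In a second line of work, Glock, Joos, Kim, K\"uhn and Osthus solved the Oberwolfach problem for large $n$ and proposed the following.

\begin{conjecture}[\cite{GJKKO}]\label{conj}
For every $\Delta$ and all large $n$, the graph $K_n$ decomposes into any family of regular $n$-vertex graphs whose degrees are at most $\Delta$ and sum to $n-1$.
\end{conjecture}

Keevash and Staden~\cite{KS1} proved this for $2$-regular graphs. Ehard and Joos~\cite{EJ} proved it when linearly many of the graphs have linearly many vertices in components of bounded size.

Our first result covers all bounded degree families. We add isolated vertices so that every graph has $n$ vertices. A vertex is \emph{$\delta$-rare} if fewer than $\delta n$ vertices of its graph have the same degree.

\begin{theorem}\label{thm:iff}
For all $\Delta\in\N$ and $\delta>0$ there is $N$ such that the following holds for $n\ge N$. Let $\cH$ be a family of $n$-vertex graphs of maximum degree at most $\Delta$. Then $K_n$ decomposes into $\cH$ if and only if there are bijections $\sigma_H\colon V(H)\to V(K_n)$ such that
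\begin{enumerate}[label=\rm(\roman*)]
\item $\sum_{H\in\cH}d_H(\sigma_H^{-1}(v))=n-1$ for every vertex $v$, and
\item the edges with two $\delta$-rare endvertices have distinct images.
\end{enumerate}
\end{theorem}

Regular graphs have no rare vertices, so Conjecture~\ref{conj} follows. Condition (ii) cannot be omitted. Indeed, let $n$ be odd and take $K_4\cup C_{n-4}$, $2K_2\cup C_{n-4}$ and $(n-5)/2$ Hamilton cycles. Then (i) can be satisfied, but only by placing $K_4$ and $2K_2$ on the same four vertices.

The next two results need no assumption on the degree sequences.

\begin{theorem}\label{thm:trees}
For all $\Delta\in\N$ and $\delta>0$ there are $C,N$ such that the following holds for $n\ge N$. Let $\cH$ be a family of graphs of order at most $n$ and maximum degree at most $\Delta$ with $e(\cH)=\binom n2$. If $\cH$ contains $\lfloor n/2\rfloor$ trees $T$ with $\delta n\le |T|\le n-C$, then $K_n$ decomposes into $\cH$.
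\end{theorem}

By gluing small trees together at leaves, it follows that any bounded degree trees of order at most $n-C$ with at most $\binom n2$ edges in total pack into $K_n$. This fails for spanning trees~\cite[Section~9.1]{BHPT}. The results in~\cite{ABCHPT,ABCT,JKKO} need $\delta n$ in place of $C$, and an improvement was anticipated in~\cite{ABCT}.

\begin{theorem}\label{thm:linear}
For every $\Delta\in\N$ there is $C$ such that every family $\cH$ of graphs of order at most $n$ and maximum degree at most $\Delta$ with $e(\cH)\le\binom n2-Cn$ packs into $K_n$.
\end{theorem}

This replaces the leftover $o(n^2)$ of~\cite{KKOT} by one of optimal order: if $\Delta\ge2$ divides $n$, then copies of $K_{\Delta+1}$ miss at least $\Delta-1$ edges at each vertex.

\subsection{Quasi-random graphs}

Let $G$ have $n$ vertices. A vertex set $T$ is \emph{$\eps$-typical} (for the density $p$) if every $T'\sub T$ has $(1\pm\eps)p^{|T'|}n$ common neighbours. As in~\cite{JKKO}, we call $G$ \emph{$(\eps,p)$-quasi-random} if all sets of size at most two are $\eps$-typical.

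A pair $(a,b)$ is \emph{$\eta$-common} in $\cH$ if at least $\eta n$ members of $\cH$ contain both $\eta n$ vertices of degree $a$ and $\eta n$ vertices of degree $b$. Congruence modulo $0$ means equality. Our main theorem says that once a few vertices of exceptional degree have been embedded, a congruence is the only obstruction to a decomposition.

\begin{theorem}\label{thm:main}
For all $\Delta\in\N$ and $\eta>0$ there are $N$ and $\eps>0$ such that the following holds for $n\ge N$ and $p\ge\eta$. Let $G$ be an $(\eps,p)$-quasi-random graph on $n$ vertices. Let $\cH$ be a family of at most $n/\eta$ graphs on $n$ vertices of maximum degree at most $\Delta$ with $e(\cH)=e(G)$. Let $m$ be the greatest common divisor of the differences $a-b$ over all $\eta$-common pairs, where $m=0$ if there is no non-zero difference. For each $H\in\cH$, let $r_H\in\{0,\dots,\Delta\}$, $S_H\sub V(H)$ and an injection $\psi_H\colon S_H\to V(G)$ be given such that
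\begin{enumerate}[label=\rm(\roman*)]
\item the maps $\psi_H$ pack the graphs $H[S_H]$ into $G$, each $S_H$ has size at most $\eps n$, and each vertex of $G$ lies in at most $\eps n$ of the sets $\psi_H(S_H)$;
\item for each $x\in V(H)\sm S_H$ we have $d_H(x)\equiv r_H \pmod m$, and $\psi_H(N_H(x)\cap S_H)$ is $\eps$-typical.
\end{enumerate}
Put $d^\psi_H(v):=d_H(\psi_H^{-1}(v))$ if $v\in\psi_H(S_H)$, and $d_H^\psi(v):=r_H$ otherwise. Then the maps $\psi_H$ extend to a decomposition of $G$ into $\cH$ if and only if
\begin{equation}\label{eq:cong}
d_G(v)\equiv\sum_{H\in\cH}d_H^\psi(v)\pmod m\qquad\text{for all }v\in V(G).
\end{equation}
\end{theorem}

Taking every $S_H$ to be empty gives Conjecture~\ref{conj} for quasi-random graphs.

\begin{corollary}
For all $\Delta\in\N$ and $\eta>0$ there are $N$ and $\eps>0$ such that every regular $(\eps,p)$-quasi-random graph $G$ with $p\ge\eta$ on $n\ge N$ vertices decomposes into any family of regular $n$-vertex graphs of degree at most $\Delta$ with $e(G)$ edges in total.
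\end{corollary}

We also obtain the following. With $(1/2+\delta)n$ in place of $\lfloor n/2\rfloor$, part (a) is the main theorem of~\cite{JKKO}, and part (b) for families of trees is the tree packing theorem of~\cite{ABCHPT}.

\begin{theorem}\label{thm:quasi}
For all $\Delta\in\N$ and $\delta>0$ there are $L,N\in\N$ and $c,\eps>0$ such that the following holds for $n\ge N$. Let $G$ be an $(\eps,p)$-quasi-random graph on $n$ vertices. Let $\cH$ be a family of graphs of order at most $n$ with $e(\cH)=e(G)$ which contains $\lfloor n/2\rfloor$ trees $T$ with $\delta n\le|T|\le(1-\delta)n$. Suppose that
\begin{enumerate}[label=\rm(\alph*)]
\item all graphs in $\cH$ have maximum degree at most $\Delta$, or
\item all graphs in $\cH$ are $\Delta$-degenerate with maximum degree at most $cn/\log n$, and all sets of at most $L$ vertices of $G$ are $\eps$-typical.
\end{enumerate}
Then $G$ decomposes into $\cH$.
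\end{theorem}

The bound $\lfloor n/2\rfloor$ is best possible. As observed in~\cite{JKKO}, fewer paths together with Eulerian graphs need not supply enough vertices of odd degree.

\subsection{Further work and open problems}

We do not improve the degree bound $cn/\log n$ in the conjecture of Gy\'arf\'as and Lehel. It would be interesting to extend Theorem~\ref{thm:main} to growing degrees. We also do not know whether $\delta n$ can be replaced by a constant in the definition of rare vertices, or whether one can take $C=O(\Delta)$ in Theorems~\ref{thm:trees} and~\ref{thm:linear}.

\section{Outline of the argument}

To prove Theorem~\ref{thm:main}, we set aside a sparse random subgraph $X$ of $G$. We embed a few members of $\cH$ so that, by permuting some of their vertices, they can cover any subgraph of $X$ with the right size and the right degrees modulo $m$. We then cover almost all other edges, and cover the leftover using a few edges of $X$. The rest of $X$ is absorbed. There are two difficulties.

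First, the graphs in $\cH$ may be spanning expanders, so the only local operation available is to permute vertices of high multiplicity of degree. We coordinate such permutations in boundedly many graphs to obtain a gadget which covers an arbitrary perfect matching between two given sets. This extends the idea behind the switchers of Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO}. We join these gadgets into a sparse network. Aiming for one sparse absorber which handles all leftovers is inspired by the refined absorption method of Delcourt and Postle~\cite{DP}.

Second, removing the absorber disturbs the quasi-randomness of $G$ by more than the leftover we can afford. So we need approximate decompositions whose leftover is much smaller than the error in the quasi-randomness. We embed each graph at random, class by class, following R\"odl and Ruci\'nski~\cite{RR} and~\cite{KKOT}. We then perform biased random swaps which make all edges essentially equally likely to be used. This step is analogous to the use of edge gadgets for fractional clique decompositions in~\cite{BKLMO}.

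After some preliminaries, we construct the random embedding in Section~\ref{sec:emb}, the approximate decomposition in Section~\ref{sec:approx} and the gadgets in Section~\ref{sec:gadgets}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and deduce the other theorems in Section~\ref{sec:cons}. Apart from standard tools, we use only a theorem of~\cite{ABCT}, and this only for Theorem~\ref{thm:quasi}(b).

\section{Preliminaries}

We assume $\Delta\ge2$ and ignore inessential rounding. Constants in hierarchies are chosen from right to left, and \emph{constants implicit in $O(\cdot)$ depend only on $\Delta$}. We fix an integer $h=h(\Delta)$ larger than the order of all bounded configurations below. For a host graph $\Gamma$, we write $N_\Gamma(T)$ for the common neighbourhood of $T$. We use the inequalities of Chernoff, Hoeffding (also for sampling without replacement) and Azuma in their standard forms.

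\subsection{Good sets}

A \emph{$\rho$-system} on an $n$-set $V$ is a family of subsets of size at most $h$, called \emph{good}, with the following properties. Subsets of good sets are good, all pairs are good, and for each good $T$ with $|T|<h$ there are at most $\rho n$ \emph{bad extensions}, that is, vertices $v$ such that $T\cup\{v\}$ is not good. A graph $\Gamma$ on $V$ is \emph{$(\delta,q)$-typical} if $|N_\Gamma(T)|=(1\pm\delta)q^{|T|}n$ for all good $T$.

\begin{proposition}\label{prop:good}
Suppose $1/n\ll\eps\ll\rho,p,1/h$. If $G$ is an $(\eps,p)$-quasi-random graph on $n$ vertices, then there is a $\rho$-system for which $G$ is $(\rho,p)$-typical and all $\eps$-typical sets of size at most $h$ are good.
\end{proposition}
\begin{proof}
Choose $\eps=\eps_0=\eps_1=\eps_2\ll\eps_3\ll\dots\ll\eps_h\ll\rho,p$. Call a set of size at most $h$ good if each subset $T'$ has $(1\pm\eps_{|T'|})p^{|T'|}n$ common neighbours. For $A\sub V(G)$, expanding the square gives $\sum_v(|N_G(v)\cap A|-p|A|)^2\le4\eps n^3$. So all but $\eps^{1/3}n$ vertices have $p|A|\pm2\eps^{1/3}n$ neighbours in $A$. Applying this to $A=N_G(T')$ for all $T'\sub T$ bounds the number of bad extensions of a good set $T$.
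\end{proof}

In Sections~\ref{sec:emb}--\ref{sec:gadgets} a $\rho$-system on $V$ is fixed. A \emph{copy} of a graph $J$ with $|J|\le h$ in $\Gamma$ is an embedding with a good image. Choosing one vertex at a time gives the following.

\begin{proposition}\label{prop:count}
Suppose $1/n\ll\rho\ll q,\delta$ and $\delta\ll1/h$. Let $\Gamma$ be $(\delta,q)$-typical, and let $J_0$ be an induced subgraph of a graph $J$ with $|J|\le h$. Then each copy of $J_0$ in $\Gamma$ extends to $(1\pm O(\delta))q^{e(J)-e(J_0)}n^{|J|-|J_0|}$ copies of $J$.
\end{proposition}

A \emph{$\rho$-rooted graph} is an $n$-vertex graph $H$ with an independent set $S$ of at most $\rho n$ \emph{roots} and an injection $\psi\colon S\to V$, such that $\psi(N_H(x)\cap S)$ is good for all $x\notin S$. Embeddings of rooted graphs are required to extend $\psi$.

\subsection{Flows}

\begin{proposition}\label{prop:flow}
For every $N$ there is a multigraph $Q_N$ on $[N]$, with maximum degree bounded by an absolute constant, such that the following holds for all $k\in\N$. Every $D\colon[N]\to\Z$ with $|D|\le k$ and $\sum_iD(i)=0$ is the net inflow of an integer flow with at most $k$ units on each edge of $Q_N$.
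\end{proposition}
\begin{proof}
Take a bounded degree edge expander (see~\cite{Bol}) and multiply its edges so that $e(A,[N]\sm A)\ge\min\{|A|,N-|A|\}$ for all $A$. Since $|\sum_{i\in A}D(i)|\le k\min\{|A|,N-|A|\}$, the max-flow min-cut theorem applies.
\end{proof}

\section{Random embeddings}\label{sec:emb}

It is important in this section and the next that $\delta$ need not be small compared with the density $q$. Distances and diameters are measured in $H$.

\begin{lemma}\label{lem:emb}
Suppose $1/n\ll\rho\ll q,\delta$ and $\delta\ll1/\Delta$. Let $\Gamma$ be $(\delta,q)$-typical and let $(H,S,\psi)$ be a $\rho$-rooted graph with $\Delta(H)\le2\Delta$. Then there is a random embedding $\phi$ of $H$ into $\Gamma$ such that the following hold for every $T\sub V(H)\sm S$ of diameter at most $2$ and every injection $\theta\colon T\to V\sm\psi(S)$.
\begin{enumerate}[label=\rm(E\arabic*)]
\item $\Pro[\phi|_T=\theta]=O\big((q^{-2\Delta}/n)^{|T|}\big)$.
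\item If $T$ has distance at least $3$ from $S$ and $\theta$ is a copy of $H[T]$ in $\Gamma$, then $\Pro[\phi|_T=\theta]=(1\pm O(\delta))q^{-e(H[T])}n^{-|T|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Hajnal--Szemer\'edi theorem, $V(H)\sm S$ has an equitable partition into $r:=(2\Delta)^7$ classes $X_1,\dots,X_r$ such that vertices in the same class have distance at least $7$. Partition $V\sm\psi(S)$ at random into sets $V_i$ with $|V_i|=|X_i|$, and each $V_i$ into \emph{blocks} of size between $\sqrt n$ and $2\sqrt n$. We map $X_i$ onto $V_i$ in round $i$. The procedure will abort with probability at most $\exp(-n^{1/20})$, which is negligible in (E1) and (E2), and we condition on it not aborting.

We first abort unless $|W\cap A|=(|A|/n\pm2\rho)|W|$ for every block $W$ and every set $A$ which is the common neighbourhood, or the set of bad extensions, of a good set.

\step{1}{The $i$th round}
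We maintain the invariant that the embedded neighbours of every non-root have a good image. For $y\in X_i$, let $N^-(y)$ be the set of its embedded neighbours. For $v\in V_i$, let $w(y,v):=q^{-|N^-(y)|}$ if $v\in N_\Gamma(\phi(N^-(y)))$ and mapping $y$ to $v$ preserves the invariant. Otherwise let $w(y,v):=0$. No two vertices of $X_i$ have a common neighbour, so any bijection $X_i\to V_i$ along positive weights extends the embedding and preserves the invariant. Every block $W\sub V_i$ satisfies $\sum_{v\in W}w(y,v)=(1\pm2\delta)|W|$. We abort unless
\begin{equation}\label{eq:col}
\sum_{y\in X_i}\prod_{v\in U}w(y,v)=(1\pm C_i\delta)|X_i|\quad\text{for all }U\sub V_i\text{ with }|U|\in\{1,2\}.
\end{equation}
Here $C_i=O(1)$ is determined in Step~2. Split $X_i$ at random into sets $X_W$ with $|X_W|=|W|$, one for each block $W\sub V_i$. Abort unless each $X_W$ satisfies \eqref{eq:col} with $C_i+1$ in place of $C_i$. By Hoeffding's inequality this last abort is very unlikely.

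Fix $W$, and let $P$ be the matrix on $X_W\times W$ obtained by scaling the rows of $w$ to have sum~$1$. Put $\lambda(v):=1-\sum_yP(y,v)$ and $R(v,v'):=\sum_yP(y,v)P(y,v')$. Then $\lambda(v)=O(\delta)$, $\sum_v\lambda(v)=0$ and $R(v,v')\ge1/(2|W|)$ for $v\ne v'$. Define
\[
P'(y,v):=P(y,v)+\sum_{v'\in W\sm\{v\}}\frac{\lambda(v)-\lambda(v')}{|W|}\cdot\frac{P(y,v)P(y,v')}{R(v,v')}.
\]
The correction does not change the row sums, by antisymmetry. It adds $\lambda(v)$ to column $v$, and it changes each entry by a factor $1\pm4\max|\lambda|$. So $P'$ is doubly stochastic. By Birkhoff's theorem we can choose a random bijection $X_W\to W$ with
\begin{equation}\label{eq:marg}
\Pro[\phi(y)=v]=P'(y,v)=(1\pm O(\delta))\,w(y,v)/|W|.
\end{equation}
We do this independently for all blocks. The implicit constant depends only on $C_i$ and $\Delta$.

\step{2}{Verifying \eqref{eq:col}}
Let $T$ have diameter at most $2$ and distance at least $3$ from $S$. Let $B$ be the set of vertices within distance $2$ of $T$. Then $B$ contains no root and at most one vertex of each class. Given a good set $U$ with $|U|\le|T|+1$, call $U$ \emph{safe for $T$} at a given time if $U$ together with the image of the embedded part of $B$ is good.

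Suppose that $U$ is safe before round $j$ and that $y\in B\cap X_j$. Condition on the past and on the sets $X_W$ of round $j$. By \eqref{eq:marg}, the set $U$ becomes unsafe with probability at most $\sqrt\rho$. Suppose also that $y$ has a neighbour in $T$, and let $U'\sub U\sm(V_1\cup\dots\cup V_{j-1})$. Then $N^-(y)\sub B$, so $U'\cup\phi(N^-(y))$ is a disjoint union and is good. Hence \eqref{eq:marg} gives
\begin{equation}\label{eq:onestep}
\Pro[\phi(y)\in N_\Gamma(U')\text{ and $U$ stays safe}]=(1\pm O(\delta))q^{|U'|}.
\end{equation}

Now fix $U$ as in \eqref{eq:col}. For $x\in X_i$ at distance at least $3$ from $S$ and $0\le j<i$, let
\[
Y_j(x):=\mathbf 1[U\text{ is safe for $\{x\}$ after round }j]\prod_{y\in N_H(x)\cap(X_1\cup\dots\cup X_j)}q^{-|U|}\,\mathbf 1[\phi(y)\in N_\Gamma(U)].
\]
Then $Y_0(x)=1$, and the conditional expectation of $Y_j(x)$ is $(1\pm O(\delta))Y_{j-1}(x)$. In round $j$, each $Y_j(x)$ depends on at most one block, and each block affects $O(\sqrt n)$ vertices $x$. So by Hoeffding's inequality, $\sum_xY_j(x)$ is within $n^{4/5}$ of its conditional expectation with probability at least $1-\exp(-n^{1/15})$. In the same way, $U$ becomes unsafe for at most $2\sqrt\rho\,n$ vertices $x$ in round $j$.

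If $U$ is safe for $\{x\}$ after round $i-1$, then $Y_{i-1}(x)=\prod_{v\in U}w(x,v)$. The other $O(\sqrt\rho\,n)$ vertices of $X_i$, including those near $S$, contribute at most $q^{-4\Delta}$ each. This yields \eqref{eq:col}, with $C_i$ depending only on $C_1,\dots,C_{i-1}$ and $\Delta$.

\step{3}{The marginals}
Averaging \eqref{eq:marg} over the sets $X_W$ shows that, given the earlier rounds, $y\in X_i$ is mapped to $v\in V_i$ with probability $(1\pm O(\delta))w(y,v)/|X_i|$, up to a negligible error from aborting. The vertices of $T$ lie in distinct classes, so (E1) follows.

For (E2), write $i(y)$ for the index of the class of $y$ and put $U:=\theta(T)$. With probability $(1\pm O(\rho))\prod_{y\in T}|X_{i(y)}|/n$ we have $\theta(y)\in V_{i(y)}$ for all $y\in T$. Condition on this. The probability that $\phi|_T=\theta$ and $U$ becomes unsafe for $T$ is $O(\sqrt\rho\,(q^{-2\Delta}/n)^{|T|})$, which is negligible.

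Otherwise we reveal the vertices of $B$ in order. A vertex $y\notin T$ with $k\ge1$ later neighbours in $T$ must be mapped to a common neighbour of their $\theta$-images. By \eqref{eq:onestep} this contributes a factor $(1\pm O(\delta))q^k$. If these requirements have been met so far and $U$ is safe, then the next $y\in T$ has $w(y,\theta(y))>0$. So it contributes $(1\pm O(\delta))q^{-|N^-(y)|}/|X_{i(y)}|$. Every other vertex of $B$ contributes $1\pm\sqrt\rho$. In the product, the powers of $q$ cancel except for one factor $q^{-1}$ for each edge of $H[T]$.
\end{proof}

\section{Approximate decompositions}\label{sec:approx}

\subsection{Fractional corrections}

Let $a\in[\Delta]$ and $0\le b\le a$. An \emph{$(a,b)$-pattern} is a graph $J$ on a disjoint union $\{x,y\}\cup P\cup Q$ with $|P|=a$ and $|Q|=b$, in which $x$ and $y$ are non-adjacent and are joined to all other vertices. For a copy $\theta$ of $J$ in $\Gamma$, define the vector
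\[
Z_\theta:=\sum_{z\in P}\big(\theta(yz)-\theta(xz)\big)+\sum_{z\in Q}\big(\theta(xz)-\theta(yz)\big)\in\mathbb R^{E(\Gamma)}.
\]
It records the effect of swapping a vertex $x$ with neighbourhood $P$ and a vertex $y$ with neighbourhood $Q$. We write $\partial f(v):=\sum_{e\ni v}f(e)$, and $\|\cdot\|$ for the maximum norm.

\begin{lemma}\label{lem:lin}
Suppose $1/n\ll\rho\ll q,\delta$ and $\delta\ll1/\Delta$. Let $\Gamma$ be $(\delta,q)$-typical, let $J$ be an $(a,b)$-pattern and put $M:=q^{e(J)}n^{|J|}$. Let $f\in\mathbb R^{E(\Gamma)}$ with $\sum_ef(e)=0$. Then there are non-negative coefficients $c_\theta=O(\|f\|qn^2/M)$ such that $f^*:=f-\sum_\theta c_\theta Z_\theta$ satisfies $f^*=0$ if $a>b$, and $\|f^*\|=O(\|\partial f\|/(qn))$ if $a=b$.
\end{lemma}
\begin{proof}
Exchanging $\theta(x)$ and $\theta(y)$ negates $Z_\theta$, so we may allow negative coefficients. We use Proposition~\ref{prop:count} for all counts.

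If $a>b$, then $\partial Z_\theta$ equals $a-b$ at $\theta(y)$ and $b-a$ at $\theta(x)$, and vanishes elsewhere. For each ordered pair $(v,v')$, spread the total coefficient $(\partial f(v')-\partial f(v))/(2n(a-b))$ evenly over the copies with $\theta(x)=v$ and $\theta(y)=v'$. These coefficients have the required size. The resulting combination has norm $O(\|f\|)$ and the same image under $\partial$ as $f$. After subtracting it we have $\partial f=0$. So in both cases it suffices to achieve $\|f^*\|=O(\|\partial f\|/(qn))$.

Define a graph $F$ as follows. Start with a cycle $u_0u_1\dots u_5$, where $u_6:=u_0$, and a vertex $u^*$ joined to $u_0,u_2,u_4$. Fix $z\in P$. For each $i\in\{0,2,4\}$, add $|J|-3$ new vertices and create two copies of $J$ on them. In both copies $u_i$ and $u_{i+2}$ play the roles of $x$ and $y$. The role of $z$ is played by $u^*$ in the first and by $u_{i+1}$ in the second. These six copies and the $6$-cycle are induced in $F$. The difference of the two vectors $Z$ for the index $i$ is $u_iu_{i+1}-u_{i+1}u_{i+2}+u_{i+2}u^*-u_iu^*$. Summing over $i$ gives the alternating cycle $\sum_{j=0}^5(-1)^ju_ju_{j+1}$.

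For each ordered edge $(u,v)$ of $\Gamma$, spread the coefficient $f(uv)/2$ evenly over the copies of $F$ which map $(u_0,u_1)$ to $(u,v)$. Let $f'$ be the resulting combination of alternating cycles. Then $\partial f'=0$, and $f'$ is a combination of the $Z_\theta$ with coefficients $O(\|f\|qn^2/M)$. The terms with $j=0$ contribute exactly $f$.

Consider the contribution of the copies which map $(u_j,u_{j+1})$ to a given ordered edge $(s,t)$. Put $A_1:=\{s\}$, $A_2:=N_\Gamma(s)$ and $A_3:=V$. For $j\in\{1,2,3\}$ this contribution is, up to sign,
\[
\sum_{v\in A_j}\ \sum_{u\in N_\Gamma(v)}\frac{(1\pm O(\delta))f(uv)}{2qn|A_j|},
\]
except that an $O(\rho/q)$ proportion of the terms is missing because of bad or repeated vertices. So it is $O(\|\partial f\|/(qn)+\delta\|f\|)$. The cases $j=4,5$ are symmetric. Hence
\[
\|f-f'\|\le\|f\|/2+O(\|\partial f\|/(qn))\quad\text{and}\quad\partial(f-f')=\partial f.
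\]
Repeat this with $f-f'$ in place of $f$. The norm decreases geometrically until it is $O(\|\partial f\|/(qn))$. If $\partial f=0$, we pass to the limit.
\end{proof}

Let $\cF$ be a family of $\rho$-rooted graphs of maximum degree at most $\Delta$. We call $\cF$ \emph{$(\rho,\eta)$-suitable for $\Gamma$} if the following hold for some $a\ge\max\{b,1\}$.
\begin{enumerate}[label=(S\arabic*)]
\item Each vertex is the image of a root in at most $\rho|\cF|$ members of $\cF$.
\item At least $\eta|\cF|$ members have $\eta n$ vertices of degree $a$ and $\eta n$ vertices of degree $b$.
\item If $a=b$, then within each member all non-roots have the same degree, and the degrees of $\Gamma$ differ by at most $\rho n$.
\end{enumerate}

\begin{lemma}\label{lem:frac}
Suppose $1/n\ll\rho\ll q,\delta$ and $\delta\ll\eta,1/\Delta$. Let $\Gamma$ be $(\delta,q)$-typical, let $\cF$ be $(\rho,\eta)$-suitable for $\Gamma$, and put $\bar e:=e(\cF)/|\cF|$. Then there are a uniformly random $H\in\cF$ and a random embedding $\phi$ of $H$ into $\Gamma$ such that
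\begin{enumerate}[label=\rm(\roman*)]
\item $\Pro[e\in\phi(H)]=(1\pm\sqrt\rho)\,\bar e/e(\Gamma)$ for all $e\in E(\Gamma)$, and
\item any two distinct vertices have a common neighbour in $\phi(H)$ with probability at most $3\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\delta\ll\eta'\ll\eta,1/\Delta$. In each graph as in (S2), greedily pick many pairs $(x,y)$ with $d(x)=a$ and $d(y)=b$, such that all picked vertices have distance at least $5$ from each other and from the roots. Joining $x$ to $N(y)$ and $y$ to $N(x)$ turns $N[x]\cup N[y]$ into an $(a,b)$-pattern. By the pigeonhole principle we can keep at least $\eta'n|\cF|$ pairs in total which all give the same pattern $J$. Let $H'$ arise from $H\in\cF$ by adding the edges for its kept pairs. Then $\Delta(H')\le2\Delta$, and the patterns have distance at least $3$ from the roots in $H'$.

Choose $H$ uniformly, and let $\phi_0$ be the embedding of $H'$ from Lemma~\ref{lem:emb}. Put $\mu(e):=\Pro[e\in\phi_0(H)]$. We apply (E2) to the edges of $H$ at distance at least $3$ from the roots, and (E1) to the other $O(\rho n)$ edges. By (S1), only a $2\rho$ proportion of the graphs has a root on $e$, and for these $e$ is used with probability $O(q^{-4\Delta}/n)$. Since $\bar e\ge\eta^2n/2$, we get $\mu(e)=(1\pm O(\delta))\bar e/e(\Gamma)$.

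So $f:=\bar e/e(\Gamma)-\mu$ has sum zero and norm $O(\delta/(qn))$. If $a=b$, then (S1) and (S3) give $\|\partial f\|=O(\rho/q)$. Lemma~\ref{lem:lin} yields coefficients $c_\theta=O(\delta n/M)$ with $\|f^*\|=O(\rho/(q^2n))$.

For a copy $\theta$ of $J$, let $\pi_\theta$ be the probability that $\phi_0$ maps the pattern of some kept pair according to $\theta$. By (E2) and (S1), we have $\pi_\theta\ge\eta'n/(3M)\ge c_\theta$. Obtain $\phi$ from $\phi_0$ as follows: whenever the pattern of a kept pair $(x,y)$ is mapped according to $\theta$, swap the images of $x$ and $y$ with probability $c_\theta/\pi_\theta$. Then $\phi$ embeds $H$ into $\phi_0(H')$, and its edge probabilities are $\mu+\sum_\theta c_\theta Z_\theta=\bar e/e(\Gamma)-f^*$. This proves (i).

For (ii), it suffices to consider $\phi_0(H')$. One of the two vertices is the image of a root with probability at most $2\rho$. Otherwise we apply (E1) to the $O(n)$ pairs with a common neighbour in $H'$, which gives probability $O(q^{-4\Delta}/n)$.
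\end{proof}

\subsection{The packing process}

\begin{lemma}\label{lem:approx}
Suppose $1/n\ll\rho\ll\alpha\ll\delta\ll\eta,1/\Delta$. Let $\Gamma$ be $(\delta,q)$-typical. Let $\cF$ be $(\rho,\eta)$-suitable for $\Gamma$, with $\eta n\le|\cF|\le n/\eta$ and $e(\cF)\le e(\Gamma)-\alpha n^2$. Then all but $\alpha n$ members of $\cF$ pack into $\Gamma$ so that the uncovered graph $L$ satisfies $\Delta(L)\le3e(L)/n$.
\end{lemma}
\begin{proof}
Put $\bar e:=e(\cF)/|\cF|$ and $q_t:=q(1-t\bar e/e(\Gamma))$, so that $q_t\ge\alpha$ for $t\le|\cF|$. Let $\Gamma_t$ and $\cF_t$ be the uncovered graph and the unused family after $t$ steps. While $|\cF_t|>\alpha n$, we apply Lemma~\ref{lem:frac} to embed a random member of $\cF_t$ into $\Gamma_t$. We stop early if one of the following fails:
\begin{enumerate}[label=(\alph*)]
\item $\cF_t$ is $(\sqrt\rho,\eta/2)$-suitable for $\Gamma_t$, and $e(\cF\sm\cF_t)=t\bar e\pm n^{5/3}$;
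\item $\Gamma_t$ is $(3\delta,q_t)$-typical.
\end{enumerate}
Conditions (S1) and (S3) in (a) hold deterministically. For (S3), note that each step lowers all degrees by the same amount, except at images of roots. The graphs are taken in uniformly random order, so the rest of (a) holds throughout with probability $1-o(1)$.

Fix a good set $T$ and put $Y_t:=|N_{\Gamma_t}(T)|/(q_t^{|T|}n)$. Before we stop, step $t+1$ uses each edge of $\Gamma_t$ with probability $(1\pm2\rho^{1/4})(1-q_{t+1}/q_t)$. By Lemma~\ref{lem:frac}(ii), the expected number of vertices which lose two or more edges to $T$ is $O(\sqrt\rho)$. So the conditional expectation of $Y_{t+1}-Y_t$ is at most $\rho^{1/5}/n$ in absolute value. Moreover, $|Y_{t+1}-Y_t|=O(\alpha^{-h-1}/n)$. There are at most $n/\eta$ steps. By Azuma's inequality, with probability $1-o(1)$ we have $|Y_t-Y_0|\le\delta$ for all good $T$ and all $t$ up to and including the stopping time. So the process does not stop early, and (b) gives the bound on $\Delta(L)$.
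\end{proof}

\section{Absorbing gadgets}\label{sec:gadgets}

\subsection{Permuters}\label{sec:perm}

Let $a_1,\dots,a_k$ be a list of host vertices, possibly with repetitions, and let $B$ be a set of $k$ other host vertices. We construct a partial packing, called a \emph{permuter}, which can cover any one of the graphs $\{a_j\pi(j):j\in[k]\}$, where $\pi\colon[k]\to B$ is a bijection.

Fix $d\in[\Delta]$ and let $t$ be the least prime exceeding $\max\{k,\Delta\}$. For $i\in\Z_t$ and $j\in[k]$, consider the \emph{line} $L_{ij}:=\{(\ell,i+j\ell):\ell\in[d]\}$ in $[d]\times\Z_t$. For fixed $j$ the lines partition $[d]\times\Z_t$, for fixed $i$ they are disjoint, and any two lines share at most one point. Identify the points other than $(1,0)$ with new host vertices.

Take graphs $H_i$ for $i\in\Z_t$, and in each $H_i$ take vertices $x_{i1},\dots,x_{ik}$ of degree $d$ at pairwise distance at least $5$. Map $N(x_{ij})$ bijectively onto $L_{ij}$, using $a_j$ in place of $(1,0)$. Given $\pi$, map $x_{ij}$ to $\pi(j)$ for all $i$ and $j$. These maps are injective on each $H_i$. They cover, once each,
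\begin{itemize}
\item the edges $a_j\pi(j)$,
\item all edges between $B$ and the new vertices, and
\item the images of the edges inside the sets $N(x_{ij})$.
\end{itemize}
The edges of the last kind are distinct because two lines share at most one point. Only the edges of the first kind depend on $\pi$, and each of the others contains a new vertex. We ignore these other edges when we say what a permuter covers.

\subsection{Cells}

A bounded number of permuters can realise any graph with prescribed degrees on a bounded set.

\begin{lemma}\label{lem:cell}
Let $U$ be a set and let $g\colon U\to\{0,\dots,|U|-1\}$. There are a graph $P$ and a collection of permuters, whose sizes and number are bounded in terms of $|U|$, such that $P$ has no edge inside $U$ and the following holds. For every graph $Y$ on $U$ with degree function $g$, the permuters can together cover every edge of $Y\cup P$ exactly once, and no other edge.
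\end{lemma}
\begin{proof}
Join a new vertex to all $u$ with $g(u)$ odd, and put these edges into $P$. Adding this vertex to $U$ and these edges to $Y$, we may assume that $g$ is even. Take new sets $A^+$ and $A^-$, each containing $g(u)/2$ \emph{clones} of every $u\in U$. Add to $P$ all edges between $A^+$ and $A^-$, and all edges $sw$ where $s\in A^+$, $w\in U$ and $s$ is not a clone of $w$. We use the following permuters:
\begin{enumerate}[label=(\alph*)]
\item for each clone $s\in A^+$ of $u$, one with list $(u,s,\dots,s)$ and set $U\sm\{u\}$;
\item for each clone $s'\in A^-$ of $v$, one with list $(v,s',\dots,s')$ and set $A^+$;
\item one with list $A^+$ and set $A^-$.
\end{enumerate}
Give $Y$ an Eulerian orientation. Assign to each arc $uv$ a clone $s\in A^+$ of $u$ and a clone $s'\in A^-$ of $v$, using each clone once. The permuter of $s$ covers $uv$ and all edges of $P$ from $s$ to $U$ except $sv$. The permuter of $s'$ covers $sv$ and all edges from $s'$ to $A^+$ except $ss'$. The edges $ss'$ form a perfect matching, which is covered by (c).
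\end{proof}

\subsection{The network}

A \emph{label} is a pair $uv$ of host vertices or a loop $uu$. A loop adds $2$ to the degree of its vertex.

\begin{lemma}\label{lem:net}
Suppose $1/n\ll\rho\ll1$ and $D\ge\sqrt n$. Let $X_0\sub X$ be graphs on $V$ with $\Delta(X)\le D$. Then there is a loopless multigraph of \emph{nodes} and \emph{links}, of maximum degree $O(1)$, in which each link has a label and each edge of $X$ is attached to its own node, such that the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item The labels at a node and its attached edge, if any, lie in a good set of at most three \emph{base vertices}. Each $v\in V$ is a base vertex of $O(D)$ nodes.
\item There are functions $g_i$, one for each node $i$, with the following property. For every $Y\sub X$ with the same degrees as $X_0$, each link can be assigned to one of its two nodes so that, for all $i$, the labels assigned to $i$, together with the edge attached to $i$ if it lies in $Y$, have degree function $g_i$.
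\end{enumerate}
\end{lemma}
\begin{proof}
Let $V=[n]$ and $s:=\lceil\sqrt n\rceil$. Obtain $X^+$ from $X$ by adding all pairs whose difference is at most $s$ or is divisible by $s$. For $uv\in E(X^+)$ with $v\ge u+2$, let $v'$ be the largest neighbour of $u$ in $X^+$ below $v$. Then $u<v'$ and $v-v'\le s$, so $uv'v$ is a triangle of $X^+$. Each vertex lies in $O(D)$ of these triangles.

Adding $uv'v$ modulo $2$ replaces $uv$ by two shorter pairs, and the path $12\dots n$ contains no cycle. So every even subgraph of $X$ is a sum of these triangles modulo $2$. Replace each triangle $uvw$ by three good triangles $uvz$, $vwz$, $wuz$, choosing the vertices $z$ greedily so that each vertex is used $O(D)$ times. We obtain a list of good triangles with the same two properties. Let $k(e)$ be the number of them which contain the pair $e$.

We define \emph{generators}, which are formal sums of labels with all degrees zero. For each triangle $uvw$ in the list take $uv+vw+wu-uu-vv-ww$. For each pair $uv$ take $k(uv)$ copies of $uu+vv-2uv$.

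We claim that for $Y$ as in (ii), the vector $Y-X_0$ is the sum of a set of generators. Its support is an even subgraph of $X$. So after subtracting suitable generators of the first kind, each pair $e$ has an even coefficient between $-k(e)-1$ and $0$. We cancel these by generators of the second kind. What remains consists of loops and has all degrees zero, so it vanishes.

Create a node for each generator, with one link for each of its terms, counted with multiplicity. For each label $e$, let the \emph{terminals} of $e$ be the links with label $e$, together with $e$ itself if $e\in E(X)$. If there are $N$ terminals, create $N$ nodes and attach one terminal to each. Join these nodes according to $Q_N$, using two parallel links with label $e$ for each edge of $Q_N$. Then (i) holds.

By default, each generator node is assigned the links of its negative terms but not those of its positive terms, and each pair of parallel links is split between its two ends. Define the $g_i$ by this assignment and $Y=X_0$.

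Given $Y$, reverse the assignment of all links at the generators in the above sum. This does not change the degree function at any generator node. For each label $e$, the number of terminals held by each of its $N$ nodes changes by at most one, where $e$ itself counts as held if it lies in $Y$. These changes sum to zero, since the chosen generators sum to $Y-X_0$. By Proposition~\ref{prop:flow} with $k=1$, they can be cancelled by reassigning parallel links.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

By (ii), every embedding of $H$ which extends $\psi_H$ has degree congruent to $d_H^\psi(v)$ at $v$. So \eqref{eq:cong} is necessary. We now assume that it holds.

\step{1}{Preparation}
Delete the edges of the graphs $H[S_H]$ from $\cH$ and their images from $G$. This preserves \eqref{eq:cong}, and the other assumptions hold with $\sqrt\eps$ in place of $\eps$. Let $\mathcal P$ be the set of pairs $a>b$ which were used to define $m$. Since $|\cH|\le n/\eta$ and $e(\cH)\ge\eta n^2/3$, after decreasing $\eta$ we may assume that all pairs in $\mathcal P$ are $\eta$-common, and that so is $(d,d)$ for some $d\ge1$. We keep $\mathcal P$ and $m$ fixed. Choose
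\[
1/n\ll\eps\ll\rho\ll\alpha\ll\gamma\ll\xi\ll\beta\ll\delta\ll\eta,1/\Delta,
\]
and take a $\rho$-system from Proposition~\ref{prop:good}. Each $H\in\cH$ is now a $\rho$-rooted graph.

Put each edge of $G$ independently into $X^-$ with probability $\gamma$, and into $X_0$ with probability $\xi/2-\gamma$. Let $X:=X_0\cup X^-$. We fix an outcome in which $X$ is $(\delta/2,\xi p/2)$-typical and the degrees of $X^-$ are $\gamma pn\pm\eps n$. In particular, $\Delta(X)\le\xi n$.

\step{2}{The absorber}
We construct $\cA\sub\cH$ with $|\cA|=O(\beta n)$ and a graph $A\sub G-X$ such that
\begin{equation}\label{eq:abs}
\parbox{0.85\textwidth}{\em $A\cup Y$ decomposes into $\cA$, extending the maps $\psi_H$, for every $Y\sub X$ with $e(Y)=e(X_0)$ and $d_Y(v)\equiv d_{X_0}(v)\pmod m$ for all $v$.}
\end{equation}
The absorber consists of gadgets with fewer than $h$ vertices each. We choose their new vertices one at a time. Each is required to keep the vertex set of its gadget good, and to be joined to the earlier vertices of the gadget by unreserved edges of $G-X$, which we then reserve. The reserved graph will have maximum degree $O(\xi^{1/4}n)$, so there are always at least $p^hn/2$ choices.

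\emph{Switches.} For each $(a,b)\in\mathcal P$ and each edge of $Q_n$, viewed as a pair of host vertices in either order $(v,v')$, we create $k$ \emph{switches}. Here $k=O(\xi n)$ is specified below. A switch consists of $v,v'$ and $a+b$ new vertices. It will host vertices $x,y$ of degrees $a,b$ from one graph, with $N(x)\cup N(y)$ mapped onto the new vertices. By default $x$ is mapped to $v$ and $y$ to $v'$. Flipping the switch moves $a-b$ units of degree from $v$ to $v'$. We choose the new vertices so that no vertex is used more than $\xi^{1/2}n$ times.

Let $X_1$ consist of the $2(a+b)$ edges between $\{v,v'\}$ and the new vertices, for all switches. Let $X_1'$ consist of those edges of $X_1$ which are not covered by default.

Let $Y$ be as in \eqref{eq:abs} and put $D:=d_Y-d_{X_0}$. Then $|D|\le\xi n$ and $\sum_vD(v)=0$. If $m=0$, then $D=0$ and there are no switches. Otherwise write $m=\sum_{(a,b)\in\mathcal P}\lambda_{ab}(a-b)$ with integers $\lambda_{ab}=O(1)$, and let $k:=\lceil\xi n\max|\lambda_{ab}|\rceil$. Apply Proposition~\ref{prop:flow} to each function $\lambda_{ab}D/m$. This tells us how to flip switches so that the degrees they cover change by $D$. In both cases, $Y$ together with the uncovered edges of $X_1$ forms a graph $Y^*$ with the same degrees as $X_0\cup X_1'$.

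\emph{Cells.} Apply Lemma~\ref{lem:net} to $X_0\cup X_1'\sub X\cup X_1$, where the maximum degree is $O(\xi^{1/2}n)$. Each node gives a gadget, which initially consists of its base vertices. For each link with label $uv$, add two new vertices $s,s'$ to the gadgets of both its nodes, keeping both vertex sets good. For these vertices we only require and reserve the edges $us,ss',s'v$.

Given the assignment of links for $Y^*$, we ask the node to which a link is assigned to cover $us$ and $s'v$, and we ask the other node to cover $ss'$. We also ask each node to cover its attached edge if this lies in $Y^*$. The graph requested from node $i$ has degree function $g_i$ on the base vertices and degree $1$ on the link vertices, whatever $Y$ is. So we can add to the gadget the graph $P$ and the permuters of Lemma~\ref{lem:cell}, including the new vertices required in Section~\ref{sec:perm}. There are $O(\xi^{1/2}n^2)$ nodes, so we can choose all these vertices so that none is used more than $\xi^{1/4}n$ times.

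For a suitable state of the switches and permuters, the covered edges are now exactly $Y$ and a fixed set of reserved edges, each covered once.

\emph{Allocating graphs.} For each pair in $\mathcal P\cup\{(d,d)\}$, put into $\cA$ a separate set of $\beta n$ graphs with $\eta n$ vertices of each of the two degrees. In each such graph choose $\beta n$ \emph{sites} of each of these degrees, at distance at least $5$ from each other and from $S_H$. A switch needs two sites in one graph. A permuter needs at most $h$ sites of degree $d$ in each of at most $h$ graphs. We allocate these greedily, using only graphs in which none of the host vertices concerned is occupied yet. This excludes $O(\xi^{1/4}n)$ graphs, and $O(\xi^{1/2}n/\beta)$ graphs have too few free sites, so the allocation succeeds.

In each $H\in\cA$, declare the used sites and their neighbours to be further roots, in their default positions, and delete the edges among them. The root neighbours of a non-root lie either in $S_H$ or in the neighbourhood of a single site. So we obtain an $O(\beta)$-rooted graph. Embed these graphs one by one by Lemma~\ref{lem:emb}, avoiding $X$, the reserved edges and the edges used earlier. The available graph is always $(\delta,p)$-typical, as only $O(\beta n)$ edges at each vertex are missing from $G$.

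All neighbours of a used site are roots, so we can still change the states of all switches and permuters. Let $A$ be the set of covered edges outside $X$ when $Y=X_0$. Then \eqref{eq:abs} holds.

\step{3}{The approximate decomposition}
The graph $\Gamma:=G-X-A$ is $(\delta,p)$-typical. Choose a family $\cL\sub\cH\sm\cA$ of graphs with $\eta n$ vertices of degree $d$ each, such that $0\le e(\cL)-e(X^-)-\alpha n^2\le\Delta n$. Then $\gamma\eta n/(2\Delta)\le|\cL|\le3\gamma n/\eta$. Put $\cF:=\cH\sm(\cA\cup\cL)$. Since $e(\cA)=e(A)+e(X_0)$, we have $0\le e(\Gamma)-\alpha n^2-e(\cF)\le\Delta n$.

The family $\cF$ is $(\rho,\eta^2/2)$-suitable for $\Gamma$. If $m>0$, we use any pair in $\mathcal P$. If $m=0$, we use $(d,d)$. Then (S3) holds because \eqref{eq:cong} and \eqref{eq:abs} with $Y=X_0$ give
\[
d_\Gamma(v)=\sum_{H\notin\cA}d_H^\psi(v)-d_{X^-}(v)=\sum_{H\notin\cA}r_H-\gamma pn\pm O(\sqrt\eps\,n).
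\]
By Lemma~\ref{lem:approx}, we can pack all but $\alpha n$ members of $\cF$ into $\Gamma$, leaving a graph $L$ with $\Delta(L)=O(\alpha n)$.

\step{4}{Covering the leftover}
In each $H\in\cL$ choose $\gamma n$ edges at distance at least $5$ from each other and from $S_H$. Go through the edges $uv$ of $L$. For each, map an unused chosen edge of some $H\in\cL$ onto $uv$, where neither $u$ nor $v$ is occupied in $H$ yet. Only $O(\alpha n/\gamma)$ graphs are unavailable at any time, so this succeeds.

Declare the endvertices of these edges to be roots, and delete the edges. Since pairs are good, we obtain $3\gamma$-rooted graphs. By Lemma~\ref{lem:emb}, we can embed these graphs and the remaining members of $\cF$ one by one into $X$, edge-disjointly. Indeed, this uses $O(\gamma n/\eta)$ edges at each vertex, so the unused part of $X$ stays $(\delta,\xi p/2)$-typical.

\step{5}{Absorption}
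We have decomposed $G-A-Y$ into $\cH\sm\cA$ for some $Y\sub X$. By \eqref{eq:abs}, the graph $A\cup X_0$ decomposes into $\cA$. Counting edges gives $e(Y)=e(X_0)$, and \eqref{eq:cong} gives $d_Y(v)\equiv d_{X_0}(v)\pmod m$ for all $v$. So \eqref{eq:abs} completes the decomposition.\qed

\section{Consequences of Theorem~\ref{thm:main}}\label{sec:cons}

By \emph{merging} we mean replacing graphs with fewer than $n/4$ non-isolated vertices by disjoint unions, all but one of which have between $n/4$ and $n/2$ non-isolated vertices. This leaves at most $5n$ graphs.

\subsection{Trees in quasi-random graphs}

We use the main result of~\cite{ABCT}, in the form stated in~\cite{ABCHPT}.

\begin{theorem}[\cite{ABCT}]\label{thm:ABCT}
Suppose $1/n,\eps,c,1/L\ll\alpha,1/\Delta$. Let $G$ be an $n$-vertex graph with at least $\alpha n^2$ edges in which all sets of at most $L$ vertices are $\eps$-typical. Let $\cH$ be a family of $\Delta$-degenerate graphs of order at most $n$ and maximum degree at most $cn/\log n$ with $e(\cH)\le e(G)$. If the members of order at most $(1-\alpha)n$ have at least $\alpha n^2$ leaves in total, then $\cH$ packs into $G$.
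\end{theorem}

If the maximum degrees are at most $\Delta$ and $e(\cH)=e(G)$, then the same conclusion holds for all $(\eps,p)$-quasi-random $G$. Indeed, after merging, the pair $(1,0)$ is $\alpha/10$-common, so Theorem~\ref{thm:main} applies with $m=1$ and no roots. By adding matchings with $n/4$ edges each (and one smaller matching) to $\cH$, we obtain the following in both settings.
\begin{equation}\label{eq:pre}
\parbox{0.85\textwidth}{\em If $e(G)-e(\cH)\ge\alpha n^2$, then without any assumption on leaves, $\cH$ packs into $G$ with a leftover of maximum degree at most $4(e(G)-e(\cH))/n+2$.}
\end{equation}

In the next proof we distinguish between many leaves and many bare paths as in~\cite{ABCHPT}. The use of leaves to correct parities goes back to~\cite{JKKO}.

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Choose $1/n,\eps,c,1/L\ll\alpha\ll\beta\ll\theta\ll\delta,1/\Delta$. Let $\cT$ be the family of the $\lfloor n/2\rfloor$ given trees. We may assume that $\cT$ has fewer than $\beta n^2$ leaves, as otherwise we are done by Theorem~\ref{thm:ABCT} or its bounded degree version. Call $T\in\cT$ \emph{rich} if it has more than $\sqrt\beta n$ leaves. There are $b\le\sqrt\beta n$ rich trees. In each $T\in\cT$, call the two ends of a longest path \emph{control leaves}. Their parents are distinct and non-adjacent, since $T$ has diameter at least $4$.

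Let $R$ be a random set of $\delta n/2$ vertices. Split $G$ at random into $G_1,G_2,G_3$, where $G_1$ has expected size $e(\cH\sm\cT)+2\alpha n^2$ and each edge lies in $G_2$ with probability $\theta$. Then $G_3$ has density at least $\delta/2$. By \eqref{eq:pre}, we can pack $\cH\sm\cT$ into $G_1$ with a leftover of maximum degree $O(\alpha n)$. We can also pack the rich trees without their control leaves into $G_2-R$.

For each control leaf of a rich tree, choose a pair of $G_3$-neighbours in $R$ of the image of its parent, so that these $2b$ pairs are disjoint. Extend them to the $n-1$ consecutive pairs of some ordering of $V(G)$. Give the other pairs to the other control leaves, so that each tree gets two disjoint pairs. If one leaf is left over, it gets an arbitrary pair subject to this.

For each tree $T\in\cT$ which is not rich, let $S_T$ consist of the vertices of degree other than $2$ and their neighbours. If $T$ has $\ell$ leaves, then $|S_T|\le6\ell$. We greedily embed $T[S_T]$ without its control leaves into $G_3$, avoiding the two pairs of $T$. We first map the parent of each control leaf to a common neighbour of its pair, and reserve both edges. We then proceed in breadth-first order, so that each vertex has at most two embedded neighbours. We never choose a vertex at which $\theta n$ edges of $G_3$ have been used. This excludes $O(\beta n/\theta)$ vertices, and it ensures that at most $2\theta n$ edges are used at each vertex.

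Each control leaf can now be mapped to either vertex of its pair. Consider the difference between the number of uncovered edges at $v$ and the number of unembedded edges whose end has been mapped to $v$. These differences have even sum. Moving a control leaf changes the parity at both vertices of its pair, and the pairs contain a spanning path. So we can make all differences even.

Finally, apply Theorem~\ref{thm:main} to the uncovered graph and the graphs $T-E(T[S_T])$, padded with isolated vertices, with roots $S_T$ and $r_T=0$. The uncovered graph differs from $G_3$ by $O(\theta n)$ edges at each vertex, so it is sufficiently quasi-random. All non-roots have degree $0$ or $2$, the pair $(2,0)$ is $\delta/3$-common, and \eqref{eq:cong} holds modulo $2$.
\end{proof}

\subsection{Complete graphs}\label{sec:setup}

The remaining proofs share the following set-up. Let $\cH$ be a family of at most $n/\kappa$ graphs on $n$ vertices of maximum degree at most $\Delta$. For each $H$, let $r_H$ be a degree attained by at least $\kappa n$ vertices. There are at most $(\Delta+1)^2$ pairs of degrees. So by the pigeonhole principle we can choose $\zeta\ll\eps\ll\eta\ll\kappa,1/\Delta$, from a finite list depending only on $\kappa$ and $\Delta$, such that every $\zeta^2$-common pair is $2\eta$-common. Let $m$ be the greatest common divisor of the differences of these pairs.

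The \emph{weight} of $x\in V(H)$ is $d_H(x)-r_H$, and $x$ is \emph{exceptional} if its weight is non-zero modulo $m$. Call $H$ \emph{heavy} if it has at least $\eps n$ exceptional vertices, and \emph{light} otherwise. If $H$ has $(\Delta+1)\zeta^2n$ exceptional vertices, then $\zeta^2n$ of them have the same degree $a$, and $(a,r_H)$ is not $\zeta^2$-common. Hence there are at most $\zeta n$ heavy graphs and at most $\zeta n^2$ exceptional vertices.

Suppose that $e(\cH)=\binom n2$. Deleting the edges of the heavy graphs from $K_n$ leaves all bounded sets $O(\eps)$-typical, so Theorem~\ref{thm:main} gives the following.
\begin{equation}\label{eq:work}
\parbox{0.85\textwidth}{\em Suppose we have packed the heavy graphs and, for each light $H$, a subgraph $H[S_H]$ on $O(\eps n)$ vertices containing all exceptional vertices of $H$. Suppose each vertex of $K_n$ receives $O(\eps n)$ vertices, of total weight congruent to $\tau:=n-1-\sum_Hr_H$ modulo $m$. Then $K_n$ decomposes into $\cH$.}
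\end{equation}

Two edges \emph{collide} if they have the same image. We remove collisions by the swapping argument of Sauer and Spencer~\cite{SS}.

\begin{proposition}\label{prop:swap}
Suppose some graphs are mapped to $K_n$ so that each vertex receives at most $\mu n\ge1$ edges. Let $H$ be one of them, mapped bijectively, with $\Delta(H)\le\Delta+1$, and let $x\in V(H)$. Then for all but $O(\mu n)$ vertices $y\in V(H)$, no edge at $x$ or $y$ collides after the images of $x$ and $y$ are swapped.
\end{proposition}
\begin{proof}
We exclude $y$ if it lies in $N_H[x]$, if its image is joined by a used edge to the image of a neighbour of $x$, or if the same holds with $x$ and $y$ exchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
The conditions are clearly necessary. For sufficiency we may assume $\delta\le1/(10\Delta)$. Combine the graphs with fewer than $\delta n/2$ non-isolated vertices into disjoint unions, called \emph{groups}, all but one of which have between $\delta n/2$ and $\delta n$ non-isolated vertices. Apply the set-up to the resulting family, with $\kappa=\delta/3$ and $r_H$ a most frequent degree.

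The maps $\sigma_H$ still give an image to each non-isolated vertex of a group, though they are only injective on each original graph. By (i), the exceptional vertices mapped to any vertex have total weight congruent to $\tau$. We will preserve this. Let $\cB$ consist of the heavy graphs which are not groups, and let $S$ consist of the exceptional vertices outside $\cB$. All vertices in $S$ are $\delta$-rare. Call an edge \emph{relevant} if it lies in $\cB$ or has both ends in $S$.

\step{1}{Spreading $S$}
A \emph{bundle} is a non-empty set of at most $2\Delta$ vertices of $S$ with the same image and with total weight congruent to $0$. Remove disjoint bundles from their images for as long as possible. If $m>0$, then fewer than $m$ vertices of $S$ remain at each host vertex. If $m=0$, then no remaining weights $a>0$ and $-b<0$ both occur $\Delta$ times at the same host vertex. As $|\tau|\le\Delta\zeta n$ in this case and $|\cB|\le\zeta n$, only $O(\zeta n)$ vertices of $S$ remain at each host vertex.

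Form an auxiliary graph of maximum degree $O(1)$ from the edges inside $S$ by contracting each bundle. Place the bundles back one by one, mapping each to a vertex $v$ such that
\begin{itemize}
\item fewer than $\sqrt\zeta n$ vertices of $S$ are mapped to $v$, and none of them lies in the same original graph as a member of the bundle;
\item nothing within distance $2$ of the bundle in the auxiliary graph is mapped to $v$;
\item no new relevant edge collides with a relevant edge which is already present.
\end{itemize}
These conditions exclude at most $2\Delta\delta n+O(\sqrt\zeta n)<n$ vertices.

We claim that relevant edges $xy$ and $x'y'$ which collide now, with $x$ and $x'$ at the same vertex, also collided originally. This is clear if none of their ends was moved. Otherwise we may assume that $x$ lies in the last bundle placed among those containing these ends. By the third condition, this bundle also contains $x'$. By the second, $y$ and $y'$ lie in the same bundle or were both not moved. The claim follows.

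\step{2}{Removing collisions}
By (ii), every remaining collision involves a vertex which is not $\delta$-rare, and this vertex lies in a graph of $\cB$. By Proposition~\ref{prop:swap}, we can swap it with a vertex of the same degree so that the number of collisions drops. Hence we may assume that no relevant edges collide.

\step{3}{The groups}
Greedily embed the remaining non-isolated vertices of each heavy group, and the remaining neighbours of the exceptional vertices of each light group. We use images which are not yet used by that group, avoid collisions, and use each host vertex at most $\sqrt\zeta n$ further times. This is possible since $O(\zeta n^2)$ vertices are embedded and each group occupies at most $\delta n$ host vertices.

In a light group, all edges at exceptional vertices are now embedded. Delete them from the group and from the host, and keep one isolated root on each image of an exceptional vertex. The root maps are now injective and the congruences are unchanged. So Theorem~\ref{thm:main} applies as in \eqref{eq:work}.
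\end{proof}

For the last two theorems we need to distribute the weights almost evenly.

\begin{lemma}\label{lem:bal}
Suppose $1/n\ll\mu\ll\eps\ll1/\Delta$. Let $\cJ$ be a family of at most $\mu n$ graphs on $n$ vertices of maximum degree at most $\Delta+1$, with integer vertex weights in $[-\Delta,\Delta]$. In each graph, let an independent set of at most $\mu n$ vertices be \emph{pinned} to distinct vertices of $K_n$, each vertex of $K_n$ being used by at most two pins in total. Suppose that in all but $k$ of the graphs no weight is taken more than $(1-\eps)n$ times. Then $\cJ$ has a packing into $K_n$ which respects the pins and in which the total weights at any two vertices differ by at most $50\Delta/\eps+2\Delta k$.
\end{lemma}
\begin{proof}
A packing which respects the pins exists by Proposition~\ref{prop:swap}. Write $w_J(v)$ for the weight of the vertex of $J$ at $v$. Let $W(v)$ be the sum of $w_J(v)$ over all $J$ other than the $k$ excluded graphs. Choose the packing to minimise $\sum_vW(v)^2$, and suppose that two values of $W$ differ by more than $50\Delta/\eps$. Then there is an interval $I$ of length $5\Delta$ such that $W(v)\in I$ for at most $\eps n/4$ vertices, and the sets $A$ and $B$ of vertices with values above and below $I$ are non-empty. By symmetry we may assume $|B|\ge n/3$.

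Fix a graph $J$ which contributes to $W$, and let $A_J$ be the set of vertices in $A$ used by its pins. Let $b$ be the least value taken by $w_J$ at least $\sqrt\mu n$ times on $B$. Then $w_J\le b$ on $A\sm A_J$, since otherwise Proposition~\ref{prop:swap} gives a swap which decreases $\sum_vW(v)^2$. At least $\eps n$ vertices have $w_J\neq b$. So at least $\eps n/2$ vertices lie either in $A$ with $w_J<b$ or in $B$ with $w_J>b$. Hence the average of $w_J$ on $B$ minus its average on $A$ is at least
\[
\eps/2-O(\sqrt\mu)-2\Delta|A_J|/|A|\ge-2\Delta|A_J|/|A|.
\]
Summing over $J$ shows that the average of $W$ on $A$ exceeds that on $B$ by at most $4\Delta$. This contradicts the choice of $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We may assume that $n$ is large compared with $C$: once this case is proved, enlarging $C$ makes the statement vacuous for smaller $n$. Add single edges so that $e(\cH)=\binom n2-Cn$, merge, and apply the set-up with $r_H$ a most frequent degree. We take $C$ large compared with $\Delta/\eps$ for all $\eps$ in the finite list.

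For light $H$, let $S_H$ be the set of its exceptional vertices. Combine the graphs $H[S_H]$ into disjoint unions, all but one of which have between $\eps n$ and $2\eps n$ vertices, and pad these with isolated vertices of weight $0$. Apply Lemma~\ref{lem:bal} with $\mu=\sqrt\zeta$, $k=1$ and no pins to these unions and the heavy graphs. Let $W(v)$ be the total weight at $v$.

We have $\sum_v(\tau-W(v))\equiv2Cn\pmod m$. So there are integers $f(v)\equiv\tau-W(v)\pmod m$ with $1\le f(v)\le4C$ and $\sum_vf(v)=2Cn$. For $m=0$ this uses that $W$ is almost constant. By the Erd\H os--Gallai theorem, there is a graph $F$ on $V(K_n)$ with degree function $f$.

If $F$ contains a used edge $uv$, choose $u'v'\in E(F)$ disjoint from $uv$ such that $uu'$ and $vv'$ are neither used nor in $F$. Replace $uv,u'v'$ by $uu',vv'$. Such an edge exists, as only $O(C\mu n)$ of the $Cn$ edges of $F$ are unsuitable. So we may assume that $F$ avoids all used edges. Now \eqref{eq:work} applies, with $F$ as a further heavy graph with $r_F=0$.
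\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
Let $\cT$ be the family of the $\lfloor n/2\rfloor$ given trees, and merge the other graphs. For $T\in\cT$, choose $r_T\in\{1,2\}$ attained by at least $\delta n/4$ vertices. For the other graphs let $r_H$ be a most frequent degree, and apply the set-up. Let $k$ be large compared with $1/\zeta$ for all $\zeta$ in the finite list, and put $C:=k+2$.

For some $r\in\{1,2\}$ there is a family $\cT'\sub\cT$ of at least $n/5$ light trees with $r_T=r$. From each $T\in\cT'$ we hold back $k$ isolated vertices, each of weight $-r$. In every $T\in\cT$, choose two \emph{control leaves} with distinct parents. Give each control leaf another isolated vertex as its \emph{partner}, and temporarily join the partner to the parent of the leaf. Weights are still computed from the original degrees. For light $H$, let $S_H$ consist of the exceptional vertices which are not held back, together with any control leaves, partners and parents.

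Combine the graphs $H[S_H]$ into disjoint unions, closing a union as soon as it contains $\eps n$ exceptional vertices or parts of $\zeta n$ trees from $\cT$. Pad the unions with isolated vertices of weight $0$. At most $1/\zeta+1$ of them have fewer than $\eps n$ exceptional vertices.

Let $V(K_n)=[n]$. List the pairs $\{1,2\},\{3,4\},\dots$, then $\{2,3\},\{4,5\},\dots$, and finally $\{n,1\}$ if $n$ is even. List the control leaves so that those in the same tree, and those in the same union, are consecutive. Pin the $i$th control leaf and its partner to the $i$th pair. The pins within each union and each heavy tree are then distinct. Apply Lemma~\ref{lem:bal} with $\mu=\sqrt\zeta$ to the unions and the heavy graphs. Let $s(v)$ be the total weight at $v$ minus $\tau$. The values of $s$ differ by $O(1/\zeta)$, and $\sum_vs(v)\equiv rk|\cT'|\pmod m$.

Swapping a control leaf with its partner changes $s$ by one at both vertices of its pair, and creates no collision. The pairs contain a spanning path. So if $r=2$ and $m$ is even (including $m=0$), we can make every $s(v)$ even. Now delete the temporary edges. In all cases there are integers $j(v)$ with
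\[
rj(v)\equiv s(v)\pmod m,\qquad0\le j(v)\le2k,\qquad\sum_vj(v)=k|\cT'|.
\]
Indeed, for $m=0$ we take $j=s/r$. For $m>0$ the congruences determine $j(v)$ modulo $m/\gcd(m,r)$, consistently with the required sum, and we take each $j(v)$ within $m$ of $k|\cT'|/n$.

Map $j(v)$ of the held-back vertices to each $v$. Suppose that such a vertex $x$ of a tree $T$ shares its image $v$ with another vertex of $T$. There are at least $kn/5$ held-back vertices. Only $O(\eps kn)$ of them lie on a vertex used by $T$ or belong to a tree which uses $v$. Exchanging $x$ with any other one removes this conflict and creates no new one. So we can make the maps injective on each tree, and \eqref{eq:work} completes the proof.
\end{proof}

\end{document}
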